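\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\def \CP {{\mathbf{CP}}^{2}}
\def \R {\mathbf{R}}
\def \Z {\mathbf{Z}}
\def \bd {\partial}
\def \x {\times}
\def \sm {\setminus}
\def \ve {\varepsilon}
\def \z {\zeta}
\def \wt {\widetilde}
\def \ssw {\text{SW}}
\def \re {\operatorname{Re}}
\def \im {\operatorname{Im}}

\begin{document}

\baselineskip.5cm

\title[Clasps and cusp neighborhoods]{Clasps, cusp neighborhoods, and families of contractible 4-manifolds bounded by a Brieskorn sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

The smooth $4$-dimensional Poincar\'e conjecture asks whether $S^3$ bounds only one contractible $4$-manifold. The same question can be put to the next simplest homology spheres, the Brieskorn spheres. In 1979 Selman Akbulut and Rob Kirby \cite{AK} showed that $\Sigma(2,3,13)$, $\Sigma(2,5,7)$, and $\Sigma(3,4,5)$ bound contractible manifolds, and Andrew Casson and John Harer \cite{CH} soon found infinitely many more examples. Some of these spheres have since been filled in several ways, but the fillings have not been told apart (see \cite{Sa1}). The first compact contractible $4$-manifolds which are homeomorphic and not diffeomorphic are due to Akbulut and Daniel Ruberman \cite{AR}. Robert Gompf \cite{G} obtained infinite families, and Kyle Hayden, Thomas Mark, and Lisa Piccirillo \cite{HMP} found pairs of Mazur type. These constructions all start from a cork, and the boundaries they produce are not Seifert fibered. Alberto Cavallo \cite{Ca} has recently found exotic pairs with Brieskorn boundary and nonzero definite intersection form.

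As far as we know, it has remained open whether any Brieskorn sphere bounds two nondiffeomorphic contractible manifolds. In this paper we show that $\Sigma(2,3,13)$ bounds infinitely many, all of them homeomorphic. They stay distinct after connected sum with arbitrary homotopy $4$-spheres, so they are not accounted for by the exotic spheres which have lately been proposed (see \cite{X}). They are not obtained from one another by regluing, and we do not decide whether a Seifert fibered homology sphere can bound a cork \cite[Problem H]{Sa2}.

Our method comes from the double node construction of Ronald Fintushel and Ronald Stern \cite{FS3}. Their idea is that after knot surgery on an elliptic surface, a disk which is punctured by the knot can be repaired with vanishing disks. They use it to find an immersed sphere with one double point. We apply it to the clasp disk of a twist knot, and we use the circle factor of the surgery to separate the two sheets of the clasp. The result is an embedded sphere of self-intersection $-3$ which leaves an $\wt{E}_8$ fiber intact. This sphere and the fiber carry all the second homology of the surgered $E(1)$, and their complement turns out to be contractible.

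The last two sections give applications to the orbifold form of the question of whether $\CP$ has an exotic smooth structure. We show that a log del Pezzo surface with $b_2=1$, one cyclic quotient singularity, and simply connected smooth locus has infinitely many smooth structures. We also show that $S^5$ has infinitely many pseudofree circle actions which are topologically equivalent and smoothly distinct.

\section{Knot surgery, Seiberg-Witten invariants, and plumbings}

\subsection{Knot surgery}\label{ks} Let $N(F)$ be a tubular neighborhood of a smooth fiber of the rational elliptic surface $E(1)$, and let $E$ be the closure of its complement. Let $K$ be a knot in $S^3$ with exterior $Y$. The knot surgery manifold of \cite{FS2} is
\[ E(1)_K=E\cup_\phi (S^1\x Y), \]
where $\phi$ takes a longitude of $K$ to a normal circle of $F$. It is simply connected, with $b^+=1$ and $b^-=9$.

Every orientation-preserving diffeomorphism of $\bd E=T^3$ extends over $E$ (\cite{Ma}, \cite[Theorem 8.3.11]{GS}), and $S^1\x Y$ has an orientation-reversing diffeomorphism. Hence \emph{any} diffeomorphism $\phi:\bd(S^1\x Y)\to\bd E$ yields $E(1)_K$, oriented by $E$. In particular, $K$ and its mirror image give the same manifold.

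\subsection{Seiberg-Witten invariants} A closed simply connected $4$-manifold with $b^+=1$ and $b^-\le 9$ has a small-perturbation Seiberg-Witten invariant which does not depend on the metric \cite[\S2]{FS3}. This invariant is unchanged by connected sum with a homotopy $4$-sphere (\cite{KMT}; cf.\ \cite{HK} for $b^+=1$).

For $n\ge0$ let $T(n)$ be the twist knot with Alexander polynomial $nt-(2n-1)+nt^{-1}$, where $T(0)$ is the unknot, and set $X_n=E(1)_{T(n)}$. By \cite{Sz,FS2} (see \cite[\S5]{FS3}), $\ssw_{X_n}$ has absolute value $n$ on $\pm[F]$ and vanishes on all other classes. This gives:

\begin{lem}\label{sw} If $H$ and $H'$ are homotopy $4$-spheres and $X_n\# H$ is diffeomorphic to $X_m\# H'$, then $n=m$. \qed
\end{lem}

\subsection{Plumbings} Let $N$ be a plumbing of disk bundles over $2$-spheres according to a tree. If we plumb at real points, complex conjugation on each bundle defines an orientation-preserving involution $\tau$ of $N$. It reverses the orientation of the normal circle to each sphere.

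The group of isotopy classes of diffeomorphisms of $\Sigma(2,3,13)$ has order two, and its nontrivial element reverses the orientation of the Seifert fibers \cite{BO}. An orientation-preserving diffeomorphism of a lens space whose fundamental group has prime order is isotopic to the identity or to complex conjugation \cite{Bon}. In each case the classes in question are represented by the identity and by $\tau|_{\bd N}$. Thus

\begin{lem}\label{ext} If $N$ is a star-shaped plumbing with boundary $\pm\Sigma(2,3,13)$, then every diffeomorphism of $\bd N$ extends over $N$. If $N$ is a linear plumbing and $\pi_1(\bd N)$ has prime order, then every orientation-preserving diffeomorphism of $\bd N$ extends over $N$. \qed
\end{lem}

\section{Clasps and cusp neighborhoods}\label{clasp}

The factorization $(ab)^6=(ab)^5\,a\,b$ gives an elliptic fibration of $E(1)$ with an $\wt{E}_8$ fiber, two nodal fibers, and a section $\sigma$ of self-intersection $-1$. The vanishing cycles $a$ and $b$ of the nodal fibers form a basis of $H_1(F;\Z)$, so these two fibers make up a cusp neighborhood. Write $N(F)=F\x D^2$, with $F=\R^2/\Z^2$ and $\sigma\cap N(F)=\{0\}\x D^2$. Transport the vanishing cycles to $\bd N(F)$ over disjoint arcs, using a connection for which $\sigma$ is horizontal. We obtain three disjoint disks in $E$, namely $\Delta_0=\sigma\cap E$ and the vanishing disks $\Delta_a$ and $\Delta_b$. They have the following properties:
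\begin{itemize}
\item[(i)] $\bd\Delta_0=\{0\}\x\bd D^2$, while $\bd\Delta_a$ and $\bd\Delta_b$ lie in two different fibers of $F\x\bd D^2$ and represent $a$ and $b$.
\item[(ii)] Each disk has self-intersection $-1$ relative to the \emph{fiber framing} of its boundary. On $\bd\Delta_0$ this framing is a constant vector tangent to $F$. On the other two curves it is the normal direction inside the fiber.
\item[(iii)] $\Delta_a$ and $\Delta_b$ miss the $\wt{E}_8$ fiber. The disk $\Delta_0$ meets it once, transversely, in its component of multiplicity one.
\end{itemize}
We shall join these disks by a pair of pants in $S^1\x Y$.

We need an explicit picture of the twist knots. Let
\[ V=\{(t,\z)\in (\R/10\Z)\x\mathbf{C}\ :\ |\z|\le 2\} \]
be an unknotted solid torus in $S^3$. Fix an integer $k$ and a smooth function $\psi$ on $[-1,11]$ which equals $\pi/2$ on $[-1,3]$ and $2\pi k$ on $[7,11]$. The map
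\[ f:[-1,11]\x[-1,1]\to V,\qquad f(t,r)=(t,\,re^{i\psi(t)}) \]
immerses a rectangle as a twisted strip. Its two ends
\[ A=\{-3\le t\le 1,\ \im\z=0,\ |\z|\le1\},\qquad B=\{-1\le t\le 3,\ \re\z=0,\ |\z|\le1\} \]
cross in a clasp along the arc $\{|t|\le1,\ \z=0\}$, and there are no other double points. After the corners are rounded, the boundary of the strip is a twisted Whitehead double $K$ of the unknot. As $k$ varies we obtain every twist knot up to mirror image. Choose $k$ so that $K$ is $T(n)$ or its mirror image.

The knot pierces $A$ at $(-1,0)$ and $B$ at $(1,0)$. So if $Y$ is the complement of a thin tubular neighborhood of $K$, then $P=f^{-1}(Y)$ is a pair of pants. (These are the immersed pants studied by Agol \cite{Ag}.) One boundary component $c_0$ runs once along $K$, meeting each meridian once. The other two are meridians $c_A\subset A$ and $c_B\subset B$. The double arc has two preimages in $P$: an arc $\gamma_A\subset A$ from $c_A$ to $c_0$, and an arc $\gamma_B\subset B$ from $c_B$ to $c_0$.

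Cut $P$ along $\gamma_B$, and choose a smooth real function $g$ on the result such that
\begin{itemize}
\item $g=0$ except on the part of $B$ where $t<2$,
\item $g=-\frac12$ near the side of $\gamma_B$ where $\im\z>0$,
\item $g=+\frac12$ near the side of $\gamma_B$ where $\im\z<0$.
\end{itemize}
Then $g$ descends to a smooth map $P\to S^1=\R/\Z$. It is constant on $c_A$ and has degree $\pm1$ on $c_B$. It equals $0$ on $\gamma_A$ and $\frac12$ on $\gamma_B$, so $(g,f)$ is a proper embedding of $P$ in $S^1\x Y$. Call its image $\wt{P}$, and call the boundary curves $\wt{c}_0$, $\wt{c}_A$, $\wt{c}_B$. We refer to the $S^1$-coordinate $h$ as the \emph{height}. Since $f$ is an immersion, $\bd/\bd h$ is nowhere tangent to $\wt{P}$, and so it frames $\wt{P}$.

Next we choose the gluing. Write $\bd(S^1\x Y)=T^2\x K$, where $T^2$ is the product of $S^1$ and a meridian. The curve $\wt{c}_0$ is a section of the projection to $K$. A translation in each torus $T^2\x\{pt\}$ moves it to $\{0\}\x K$ and preserves $\bd/\bd h$. The curves $\wt{c}_A$ and $\wt{c}_B$ then lie in two different tori and miss the origins of those tori. Their classes are a meridian and a meridian $\pm[S^1]$, and these form a basis of $H_1(T^2;\Z)$.

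Take a linear isomorphism $T^2\to F$ which sends this basis to $(a,b)$ or to $(a,-b)$. Take also a diffeomorphism $K\to\bd D^2$ which matches the two tori with the fibers containing $\bd\Delta_a$ and $\bd\Delta_b$. Homologous nonseparating simple closed curves in a once-punctured torus are isotopic. So after a fiberwise isotopy which is fixed near the zero section, we have a diffeomorphism $\phi:\bd(S^1\x Y)\to\bd E$ with
\[ \phi(\wt{c}_0)=\bd\Delta_0,\qquad \phi(\wt{c}_A)=\bd\Delta_a,\qquad \phi(\wt{c}_B)=\bd\Delta_b. \]
On each of the three curves, $\phi$ takes the framing $\bd/\bd h$ to the fiber framing. The two choices $(a,\pm b)$ give gluings $\phi$ of opposite degrees. We will choose between them in Section~\ref{pi}.

\begin{lem}\label{sphere} The manifold $X_n$ contains a smoothly embedded sphere $S_0$ of self-intersection $-3$ which meets the $\wt{E}_8$ fiber once, transversely, in its component of multiplicity one.
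\end{lem}
\begin{proof} By Section~\ref{ks}, $E\cup_\phi(S^1\x Y)=X_n$. Let $S_0=\wt{P}\cup\Delta_0\cup\Delta_a\cup\Delta_b$. The fiber framings extend over $\wt{P}$, so (ii) gives $S_0^2=-1-1-1$. The last assertion is (iii).
\end{proof}

The manifold $X_1$ is the Dolgachev surface $E(1)_{2,3}$, and there spheres of self-intersection $-3$ are already known from complex geometry \cite{I}.

\section{Families of homology balls}\label{constr}

The sphere $S_0$ and the components $S_1,\dots,S_9$ of the $\wt{E}_8$ fiber form the following configuration $C\subset X_n$. All unmarked self-intersections are $-2$.

\centerline{\begin{picture}(270,70)(-15,-22)
\put(0,0){\line(1,0){240}}
\multiput(0,0)(30,0){9}{\circle*{3}}
\put(180,0){\line(0,1){30}}
\put(180,30){\circle*{3}}
\put(-9,6){$-3$}
\put(-5,-14){$S_0$}\put(25,-14){$S_1$}\put(55,-14){$S_2$}
\put(85,-14){$S_3$}\put(115,-14){$S_4$}\put(145,-14){$S_5$}
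\put(175,-14){$S_6$}\put(205,-14){$S_7$}\put(235,-14){$S_8$}
\put(186,27){$S_9$}
\end{picture}}

\noindent A regular neighborhood $N$ of $C$ is a plumbing which does not depend on $n$. Define
\[ W_n=X_n\sm \operatorname{int}N. \]
The three legs at $S_6$ have continued fractions $2$, $3/2$, and $13/11$. So $\bd N$ is Seifert fibered with multiplicities $2,3,13$ and Euler number
\[ -2+\tfrac12+\tfrac23+\tfrac{11}{13}=\tfrac1{78}. \]
It follows that $\bd N=-\Sigma(2,3,13)$ and $\bd W_n=\Sigma(2,3,13)$. Because this is a homology sphere, $H_i(X_n;\Z)=H_i(N;\Z)\oplus H_i(W_n;\Z)$ for $i=1,2$. Both $X_n$ and $N$ have $H_1=0$ and $H_2=\Z^{10}$, so $W_n$ is a homology ball.

Since $X_n$ is simply connected, $\pi_1(W_n)$ is normally generated by the image of $\pi_1(\bd N)$. The latter group is generated by suitably based normal circles $\mu_i$ to the $S_i$, and these satisfy the plumbing relations
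\[ \mu_i=\mu_0^{2i+1}\ \ (i\le 6),\qquad \mu_7=\mu_8^2,\qquad \mu_8^3=\mu_9^2=\mu_6,\qquad \mu_5\mu_7\mu_9=\mu_6^2. \]
If $\mu_0=1$, then $\mu_i=1$ for $i\le6$ and $\mu_8^3=\mu_9^2=\mu_8^2\mu_9=1$. This forces all the $\mu_i$ to be trivial. Thus

\begin{prop}\label{ball} For each $n$, the manifold $W_n$ is a homology ball with boundary $\Sigma(2,3,13)$. It is contractible if a normal circle to $S_0$ is nullhomotopic in $X_n\sm C$. \qed
\end{prop}

\section{The fundamental group of $W_n$}\label{pi}

In this section we find four relations in $G=\pi_1(X_n\sm C)$ and show that they kill a normal circle to $S_0$. Two of them come from the strip and two from the vanishing disks. Paths are composed from left to right.

The $3$-torus $Z=S^1\x\bd V$ lies in $X_n\sm C$. Give its universal cover the coordinates $(h,t,\theta)$, where $\theta=\arg\z$, and use the origin as base point. Let $s$, $\eta$, and $u$ be the elements of $G$ given by the lattice vectors $(1,0,0)$, $(0,0,2\pi)$, and $(0,10,2\pi k)$. They commute with each other. For $w\in G$ write
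\[ w^+=sws^{-1},\qquad w^-=s^{-1}ws. \]

By a \emph{chord} we mean a path in $(S^1\x Y)\sm\wt{P}$ with endpoints on $Z$, together with lifts of its endpoints to the universal cover of $Z$. Joining the lifts to the origin turns a chord into an element of $G$. This element is unchanged when the chord and the lifts are deformed continuously. A chord may cross the strip at a point $z\in P$ as long as its height there differs from $g(z)$ modulo $1$.

For odd integers $i,j$ and real $h\notin\frac12\Z$, let $[i,j]_h$ be the chord at height $h$ in the disk $\{t=0\}$ which runs radially inward at angle $i\pi/4$ to $\z=0$, and then radially outward at angle $j\pi/4$. Its endpoints are lifted to $(h,0,i\pi/4)$ and $(h,0,j\pi/4)$. From the definition,
\begin{equation}\label{rules}
[i,j]_h\,[j,l]_h=[i,l]_h,\qquad [i,j]_{h+1}=[i,j]_h^+,\qquad [i,j]_h=[i,j+8]_h\,\eta .
\end{equation}

Let $x$ be the diameter of the disk $\{t=-2\}$ at height $\frac12$ from $\theta=-\pi/2$ to $\theta=\pi/2$. It crosses $A$. Let $y$ be the diameter of $\{t=2\}$ at height $\frac12$ from $\theta=0$ to $\theta=\pi$. It crosses $B$. Slide $y$ along the strip from $t=2$ to $t=8$, keeping it perpendicular to the strip. We have $g=0$ all along the way, and we arrive at $x$ with both lifts displaced by $(0,10,2\pi k)$. Hence
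\begin{equation}\label{r1} y=uxu^{-1}. \end{equation}

We can also slide $x$ to $t=0$, through either of the half-spaces $\re\z>0$ and $\re\z<0$, so as to miss $B$. Since $g=0$ on $A$,
\[ x=[-1,1]_h=[-3,3]_h\qquad (0<h<1,\ h\ne\tfrac12). \]
In the same way we slide $y$ to $t=0$ through $\im\z>0$ or through $\im\z<0$, so as to miss $A$. We keep its height between $g$ and $g+1$ at the point where it crosses $B$. The values of $g$ on the two sides of $\gamma_B$ give
\[ y=[1,3]_h\quad(-\tfrac12<h<\tfrac12,\ h\ne0),\qquad y=[-1,5]_h\quad(\tfrac12<h<\tfrac32,\ h\ne1). \]
By \eqref{rules} we have $[-1,1]_h[1,3]_h[3,-3]_h=[-1,5]_h\,\eta$. At $h=\frac34$ this reads
\begin{equation}\label{r2} x\,y^+x^{-1}=y\,\eta. \end{equation}

Now consider the vanishing disks. A parallel copy of $\Delta_a$ lies in $X_n\sm C$. By (ii), its boundary differs from the fiber-framed pushoff $\ell_A$ of $\wt{c}_A$ by one twist around a normal circle $\mu_A$ of $S_0$. So $\ell_A=\mu_A^{\pm1}$ in $G$, when the two loops are joined to the base point by the same path. Changing the degree of $\phi$ reverses the handedness of the twist as seen in $\bd(S^1\x Y)$, and therefore changes this sign. In the same way $\Delta_b$ gives $\ell_B=\mu_B^{\pm1}$. Along $\wt{c}_A$ and $\wt{c}_B$, the direction of $K$ and $\bd/\bd h$ are pointwise independent normal fields. So we may form $\ell_A$ and $\ell_B$ by pushing in the direction of $K$.

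Push $\wt{c}_A$ slightly into $\im\z>0$. The resulting loop has height $0$ and crosses the strip once, in $B$, next to $\gamma_B$. Base it beside this crossing, in the quadrant $\{\re\z>0,\ \im\z>0\}$, and join it to $Z$ through that quadrant, ending at $h=0$, $\theta=\pi/4$. The crossing contributes $y$. The rest of the loop passes around the end of $B$, and it can be deformed into $Z$ within $\im\z>0$ without meeting the strip. So $\ell_A=y$. The normal circle at the base point crosses $A$ from $\im\z>0$ to $\im\z<0$ at a height just below $0$, and it returns at a height just above $0$. So $\mu_A=(x^-)^{-1}x$. \emph{We now fix $\phi$ to be that one of the two gluings for which}
\begin{equation}\label{r3} y=(x^-)^{-1}x. \end{equation}

Push $\wt{c}_B$ slightly into $\re\z>0$. The resulting loop crosses the strip once, in $A$, next to $\gamma_A$. Base it beside this crossing in the same quadrant as before, and join it to $Z$ through that quadrant, ending at $h=-\frac12$, $\theta=\pi/4$. The loop passes around the end of $A$ to the side $\im\z<0$, while its height changes from $-\frac12$ to $\frac12$. This part can be deformed into $Z$ within $\re\z>0$. The loop then crosses $A$ at height $\frac12$, which contributes $x$, and it closes up one unit higher than it began. So $\ell_B=xs$. The normal circle at the base point crosses $B$ from $\re\z>0$ to $\re\z<0$ at a height just above $-\frac12$, and it returns just below $-\frac12$. So $\mu_B=y(y^-)^{-1}$, and
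\begin{equation}\label{r4} xs=\bigl(y(y^-)^{-1}\bigr)^{\ve} \end{equation}
for some $\ve=\pm1$. We will not need to know which.

\begin{lem}\label{group} Let $s,\eta,u,x,y$ be elements of a group. If $s,\eta,u$ commute with each other and \eqref{r1}--\eqref{r4} hold, then $s=1$.
\end{lem}
\begin{proof} Put $p=y$, $q=y^+$, and $v=sx$. Relation \eqref{r3} and its conjugate by $s$ say that
\[ x^-=xp^{-1},\qquad x^+=xq. \]
In particular $v^+=sx^+=vq$. Conjugating \eqref{r4} and \eqref{r2} by $s$ gives
\[ v=(qp^{-1})^{\ve},\qquad \eta=q^{-1}vqv^{-1}. \]
By \eqref{r1}, the inner automorphism $\kappa(w)=(su)^{-1}w(su)$ takes $p,q,q^+$ to $x^-,x,x^+$. It fixes $\eta$.

Suppose that $\ve=-1$, so that $v=pq^{-1}$. Then $v^+=vq$ becomes $q^+=p^{-1}q$. Applying $\kappa$ we get $xq=x^+=(x^-)^{-1}x=p$. Hence $x=pq^{-1}=v=sx$, and $s=1$.

Suppose that $\ve=1$, so that $v=qp^{-1}$. Then $v^+=vq$ and the formula for $\eta$ become
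\begin{equation}\label{eight} q^+=qp^{-1}q^2,\qquad \eta=p^{-1}qpq^{-1}. \end{equation}
Applying $\kappa$ to the first equation gives $xq=x(x^-)^{-1}x^2=xpx$, so $q=px$. Applying $\kappa$ to the second gives
\[ \eta=(x^-)^{-1}x\,x^-x^{-1}=pxp^{-1}x^{-1}=qp^{-1}x^{-1}. \]
The right side equals $vx^{-1}=s$. Since $x=p^{-1}q$, it also equals $qp^{-1}q^{-1}p$, which is $\eta^{-1}$ by \eqref{eight}. So $s=\eta$ and $s^2=1$. Then $x^+=x^-$, which means that $q=p^{-1}$. Now \eqref{eight} gives $\eta=1$, and again $s=1$.
\end{proof}

The equations \eqref{eight} describe the figure-eight knot group and its longitude. The same knot appears in Gompf's corks \cite{G}, which are also built from the clasp of a twist knot together with vanishing disks.

By Lemma~\ref{group}, the normal circle $\mu_A=(x^-)^{-1}x$ is trivial in $G$. We now have the family described in the introduction:

\begin{thm}\label{main} The manifolds $W_n$ $(n\ge0)$ are compact and contractible, with boundary $\Sigma(2,3,13)$. They are all homeomorphic rel boundary, and they are pairwise nondiffeomorphic. Furthermore, if $n\ne m$ and $H$, $H'$ are homotopy $4$-spheres, then $W_n\# H$ and $W_m\# H'$ are not diffeomorphic.
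\end{thm}
\begin{proof} Contractibility follows from Proposition~\ref{ball}. By Freedman's theory \cite{FQ}, any homeomorphism between the boundaries of two compact contractible $4$-manifolds extends to a homeomorphism of the manifolds.

A diffeomorphism $W_n\# H\to W_m\# H'$ restricts to a diffeomorphism of $\bd N$, and by Lemma~\ref{ext} this extends over $N$. So $X_n\# H$ is diffeomorphic to $X_m\# H'$, and $n=m$ by Lemma~\ref{sw}.
\end{proof}

\section{Families with $b_2=1$}\label{rank}

Omitting one sphere from $C$ can leave a disjoint union of linear chains. Let $C_1$, $C_2$, $C_3$ be the configurations obtained by omitting $S_9$, $S_7$, $S_6$, respectively. Then $C_r$ consists of $r$ negative definite chains. A chain made of a $(-3)$-sphere followed by $j$ spheres of self-intersection $-2$ has determinant $\pm(2j+3)$. So a regular neighborhood $N_r\subset\operatorname{int}N$ of $C_r$ is bounded by lens spaces whose fundamental groups have orders
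\begin{equation}\label{orders} 19\quad(r=1),\qquad 2,\,17\quad(r=2),\qquad 2,\,3,\,13\quad(r=3). \end{equation}
Set $Q_r=N\sm\operatorname{int}N_r$, which does not depend on $n$, and
\[ M_{r,n}=X_n\sm\operatorname{int}N_r=Q_r\cup W_n. \]

\begin{thm}\label{one} Fix $r\in\{1,2,3\}$. The manifolds $M_{r,n}$ $(n\ge0)$ are simply connected, with $b^+=1$ and $b^-=0$, and their boundary consists of $r$ lens spaces. They are all homeomorphic rel boundary, and they are pairwise nondiffeomorphic.
\end{thm}
\begin{proof} The group $\pi_1(M_{r,n})$ is normally generated by normal circles to the spheres of $C_r$, and these are already nullhomotopic in $X_n\sm C$. The Betti numbers are as stated because $C_r$ is negative definite of rank $9$. The homeomorphisms of Theorem~\ref{main} extend by the identity over $Q_r$.

A diffeomorphism $M_{r,n}\to M_{r,m}$ preserves orientation, since both signatures are $1$. It preserves each boundary component, since the orders in \eqref{orders} are distinct. These orders are prime, so by Lemma~\ref{ext} it extends to a diffeomorphism $X_n\to X_m$. Hence $n=m$.
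\end{proof}

For $r=1$ the homeomorphism type is an algebraic one. Start with a nodal cubic in $\CP$ and blow up its node. Then blow up eight more times, each time at a point where the proper transform of the cubic meets the newest exceptional curve. The cubic and the nine exceptional curves form an anticanonical cycle, in which the cubic has self-intersection $9-4-8=-3$. Omitting the last exceptional curve leaves a copy of the chain $C_1$. Contract this chain. The result is a projective surface $R$ with $b_2=1$ and a single singular point, a cyclic quotient of order $19$. Its anticanonical class is effective and nonzero, hence ample, so $R$ is a log del Pezzo surface.

Let $R_0$ be the complement in $R$ of an open cone neighborhood of the singular point. The group $\pi_1(R_0)$ is a quotient of the group $\Z_3$ of the complement of the nodal cubic. It is also normally generated by the image of $\pi_1(\bd R_0)=\Z_{19}$. So it is trivial. Thus $R_0$ and $M_{1,n}$ are simply connected and have the same oriented boundary, and both have intersection form $\langle19\rangle$.

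We now use a theorem of Boyer \cite[0.7, 0.8]{Boy}. Suppose that two compact simply connected smooth $4$-manifolds have the same oriented boundary, a connected rational homology sphere. The theorem says that they are homeomorphic rel boundary if some isometry of their intersection forms induces the identity on $H_1$ of the boundary. In our case a generator of $H_2(R_0,\bd;\Z)$ and a generator of $H_2(M_{1,n},\bd;\Z)$ map to generators of $\Z_{19}$ with the same self-linking. Since $19$ is prime, these agree up to sign, and so one of the two isometries has the required property.

Coning off the boundary of $M_{1,n}$ therefore gives a smooth orbifold homeomorphic to $R$. A diffeomorphism between two of these orbifolds can be isotoped to preserve the cones, so Theorem~\ref{one} implies:

\begin{thm} There are infinitely many pairwise nondiffeomorphic smooth orbifolds, each with one cyclic quotient singularity, which are homeomorphic to the log del Pezzo surface $R$. \qed
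\end{thm}

\section{Circle actions on $S^5$}

A smooth circle action is \emph{pseudofree} if it has no fixed points and only finitely many nonfree orbits. The orbit spaces of free actions on $S^5$ are the smooth homotopy $\CP$'s. Pseudofree actions correspond in the same way to orbifolds like those of Section~\ref{rank} (see \cite{FS1,K}). We go through this correspondence in order to compare the actions for different $n$.

Fix $r$ and a generator $e$ of $H^2(Q_r;\Z)\cong H^2(M_{r,n};\Z)\cong\Z$. Form the principal circle bundle over $Q_r$ with Euler class $e$, and trivialize it over $\Sigma(2,3,13)$. Since $H_1(M_{r,n};\Z)=0$, the class $e$ restricts to a generator of $H^2$ of each boundary lens space $S^3/\Z_p$. Over such a lens space the bundle is therefore $S^3\x_{\Z_p}S^1$ for a faithful character of $\Z_p$. Fill it in with $D^4\x_{\Z_p}S^1$, which has one nonfree orbit, with isotropy $\Z_p$. Call the resulting $S^1$-manifold $\widehat{Q}_r$, and set
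\[ L_{r,n}=\widehat{Q}_r\cup(W_n\x S^1). \]

The class $e$ defines an isomorphism $\pi_2(M_{r,n})\to\Z$, so the total space of the bundle over $M_{r,n}$ is $2$-connected. The nonfree orbits have codimension $4$, so $L_{r,n}$ is $2$-connected as well. It is thus a homotopy $5$-sphere, and hence diffeomorphic to $S^5$.

\begin{thm} For each $r\in\{1,2,3\}$ there are infinitely many smooth pseudofree circle actions on $S^5$ which have exactly $r$ nonfree orbits, with the isotropy orders \eqref{orders}, and which are all conjugate by homeomorphisms. No two of them are conjugate by a diffeomorphism, even up to an automorphism of $S^1$.
\end{thm}
\begin{proof} Take the product of $\mathrm{id}_{S^1}$ with a homeomorphism $W_n\to W_m$ rel boundary, and extend it by the identity over $\widehat{Q}_r$. This is an equivariant homeomorphism $L_{r,n}\to L_{r,m}$.

Suppose that there is a diffeomorphism $L_{r,n}\to L_{r,m}$ which is equivariant up to an automorphism of $S^1$. By the uniqueness of invariant tubular neighborhoods, we may assume that it preserves the chosen neighborhoods of the nonfree orbits. It then descends to a diffeomorphism $M_{r,n}\to M_{r,m}$, and $n=m$ by Theorem~\ref{one}.
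\end{proof}

\begin{thebibliography}{9999}

\bibitem[Ag]{Ag} I. Agol, {\em Pants immersed in hyperbolic $3$-manifolds}, Pacific J. Math. {\bf 241} (2009), 201--214.

\bibitem[AK]{AK} S. Akbulut and R. Kirby, {\em Mazur manifolds}, Michigan Math. J. {\bf 26} (1979), 259--284.

\bibitem[AR]{AR} S. Akbulut and D. Ruberman, {\em Absolutely exotic compact $4$-manifolds}, Comment. Math. Helv. {\bf 91} (2016), 1--19.

\bibitem[BO]{BO} M. Boileau and J.-P. Otal, {\em Scindements de Heegaard et groupe des hom\'eotopies des petites vari\'et\'es de Seifert}, Invent. Math. {\bf 106} (1991), 85--107.

\bibitem[Bon]{Bon} F. Bonahon, {\em Diff\'eotopies des espaces lenticulaires}, Topology {\bf 22} (1983), 305--314.

\bibitem[Boy]{Boy} S. Boyer, {\em Simply-connected $4$-manifolds with a given boundary}, Trans. Amer. Math. Soc. {\bf 298} (1986), 331--357.

\bibitem[CH]{CH} A. Casson and J. Harer, {\em Some homology lens spaces which bound rational homology balls}, Pacific J. Math. {\bf 96} (1981), 23--36.

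\bibitem[Ca]{Ca} A. Cavallo, {\em Mazur manifolds and symplectic structures}, preprint, arXiv:2605.15095.

\bibitem[FS1]{FS1} R. Fintushel and R. Stern, {\em Pseudofree orbifolds}, Ann. of Math. {\bf 122} (1985), 335--364.

\bibitem[FS2]{FS2} R. Fintushel and R. Stern, {\em Knots, links, and $4$-manifolds}, Invent. Math. {\bf 134} (1998), 363--400.

\bibitem[FS3]{FS3} R. Fintushel and R. Stern, {\em Double node neighborhoods and families of simply connected $4$-manifolds with $b^+=1$}, J. Amer. Math. Soc. {\bf 19} (2006), 171--180.

\bibitem[FQ]{FQ} M. Freedman and F. Quinn, ``Topology of $4$-Manifolds,'' Princeton University Press, 1990.

\bibitem[G]{G} R. Gompf, {\em Infinite order corks}, Geom. Topol. {\bf 21} (2017), 2475--2484.

\bibitem[GS]{GS} R. Gompf and A. Stipsicz, ``$4$-Manifolds and Kirby Calculus,'' Amer. Math. Soc., 1999.

\bibitem[HK]{HK} M. Hamilton and D. Kotschick, {\em Minimality and irreducibility of symplectic four-manifolds}, Int. Math. Res. Not. (2006), Art. ID 35032.

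\bibitem[HMP]{HMP} K. Hayden, T. Mark, and L. Piccirillo, {\em Exotic Mazur manifolds and knot trace invariants}, Adv. Math. {\bf 391} (2021), 107994.

\bibitem[I]{I} M.-N. Ishida, {\em An elliptic surface covered by Mumford's fake projective plane}, Tohoku Math. J. {\bf 40} (1988), 367--396.

\bibitem[K]{K} J. Koll\'ar, {\em Is there a topological Bogomolov-Miyaoka-Yau inequality?}, Pure Appl. Math. Q. {\bf 4} (2008), 203--236.

\bibitem[KMT]{KMT} D. Kotschick, J. Morgan, and C. Taubes, {\em Four-manifolds without symplectic structures but with nontrivial Seiberg-Witten invariants}, Math. Res. Letters {\bf 2} (1995), 119--124.

\bibitem[Ma]{Ma} T. Matumoto, {\em Extension problem of diffeomorphisms of a $3$-torus over some $4$-manifolds}, Hiroshima Math. J. {\bf 14} (1984), 189--201.

\bibitem[Sa1]{Sa1} O. \c{S}avk, {\em Classical and new plumbed homology spheres bounding contractible manifolds and homology balls}, arXiv:2012.12587.

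\bibitem[Sa2]{Sa2} O. \c{S}avk, {\em A survey of the homology cobordism group}, arXiv:2209.10735.

\bibitem[Sz]{Sz} Z. Szab\'o, {\em Exotic $4$-manifolds with $b^+_2=1$}, Math. Res. Letters {\bf 3} (1996), 731--741.

\bibitem[X]{X} {\em Conditional consequences of the proposed exotic four-spheres for four-manifolds and solenoids}, preprint, arXiv:2612.09805.

\end{thebibliography}
\end{document}
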